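\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\title{Reconstruction of manifolds from spectral triples\\ up to infinitesimals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\OP}{\mathrm{OP}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ox}{\otimes}
\newcommand{\del}{\partial}
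\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\maketitle

\begin{abstract}
We prove that a commutative spectral triple satisfying Connes' five conditions (dimension, regularity, finiteness, first order, orientability) is given by an elliptic first-order differential operator on a closed oriented manifold. The two supplementary hypotheses of Connes' reconstruction theorem, strong regularity and antisymmetry of the orientation cycle, are not needed. In dimension $p\geq2$ the result persists in the modified framework arising from the Dirac operator on $SU_q(2)$, where the algebraic conditions hold only modulo smoothing operators. All the defects are then removed by a unique smoothing perturbation of~$D$.
\end{abstract}

\section{Introduction}
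\label{sec:intro}

This paper identifies the commutative geometries allowed by the axioms of spectral geometry, both in their original form and in the relaxed form used for quantum groups. Let $(\A,\H,D)$ be a commutative spectral triple satisfying the five conditions of~\cite{ConnesGrav}: dimension, regularity, finiteness, first order and orientability. We prove that $\A=C^\infty(X)$ for a closed oriented manifold~$X$, and that $D$ is an elliptic differential operator of first order. In dimension $p\geq2$ we reach the same conclusion, up to a unique smoothing perturbation of~$D$, when the last two conditions are only assumed modulo smoothing operators.

That the axioms should force $\A$ to be the algebra of a manifold was conjectured by Connes in~\cite{ConnesGrav}. After work of Rennie and V\'arilly~\cite{RennieV}, he proved this in~\cite{ConnesRec} under two further hypotheses. The orientation cycle must be antisymmetric, and \emph{every} endomorphism of the module of smooth vectors must be regular. The second hypothesis, called strong regularity, can be dispensed with when the module has the rank of a spinor bundle, but in general it does not follow from the axioms. The theorem has since been adapted to Riemannian and almost-commutative geometries \cite{LordRV,Cacic}. As far as we know, the two hypotheses have not previously been removed.

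Meanwhile, quantum groups led to a weakening of the axioms. For the isospectral Dirac operator on $SU_q(2)$ of D\c{a}browski, Landi, Sitarz, van Suijlekom and V\'arilly~\cite{DLSSV}, the commutant and first-order conditions hold only up to infinitesimals of arbitrary order. The same happens on several quantum spheres \cite{DLPS,DAndreaDL}. One must then ask whether the relaxed conditions still describe manifolds, or whether they also admit spaces with no differentiable structure. The proof in~\cite{ConnesRec} does not answer this. It starts from the derivations of~$\A$ given by the matrix entries of~$[D,a]$, and these are not available when $[D,a]$ fails to commute with~$\A$.

\vspace{6pt}

Section~\ref{sec:prelim} states the conditions and gives an integration by parts formula for the Dixmier trace. In Section~\ref{sec:clifford} we combine it with the Clifford relations, which survive in the Calkin algebra, to bound the concentration of the volume measure. The multiplier used there is of the type introduced by Morawetz~\cite{Morawetz}.

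In Section~\ref{sec:almost-local} we show that an operator commuting with~$\A$ modulo smoothing operators is a bundle map plus a smoothing operator. The bundle map is a wave operator, like the symbols of Carey and Pincus~\cite{CareyP}, and it is controlled by a positive commutator, as in Mourre's theory~\cite{Mourre}. This is where $p\geq2$ is needed. Section~\ref{sec:local-D} deduces that the relaxed conditions can be made exact.

The manifold is built in Sections~\ref{sec:fields} and~\ref{sec:manifold}. From~\cite{ConnesRec} we borrow the plan of exponentiating derivations and the test of commutators against oscillating unitaries. Strong regularity is avoided by a counting argument, which shows that the symbol of~$D$ is elliptic even when its square is not scalar. Section~\ref{sec:real} treats the real structure and discusses the hypotheses.

\section{Analytic preliminaries}
\label{sec:prelim}

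Throughout, $(\A,\H,D)$ is a spectral triple with $\H\neq0$, where $\A$ is a commutative unital $*$-subalgebra of~$\B(\H)$, and $p\geq1$ is an integer. We write
$$
da:=[D,a],\qquad \La:=(1+D^2)^{1/2},\qquad \|\xi\|_s:=\|\La^s\xi\|,\qquad \br t:=1+|t|.
$$
The norms $\|\cdot\|_s$, for $s\in\Z$, define Sobolev spaces~$\H^s$, and $\E:=\bigcap_s\H^s$ is a Fr\'echet space. Inner products are linear in the second variable. The letter $C$ denotes constants that may change from line to line.

Let $\delta:=[\La,\cdot\,]$, let $\OP^0:=\bigcap_k\Dom\delta^k$ with the seminorms $\|\delta^k(T)\|$, and let $\OP^m:=\La^m\OP^0$. We use the following facts \cite[App.~B]{ConnesM}. Each $\OP^m$ is stable under adjoints and maps $\H^{s+m}$ to~$\H^s$; also
$$
\OP^m\,\OP^{m'}\subset\OP^{m+m'},\qquad [\La^r,\OP^m]\subset\OP^{m+r-1},
$$
with bounds in terms of the seminorms. A matrix over $\OP^0$ that has a bounded inverse is invertible over~$\OP^0$. For $b=b^*\in\OP^0$, Duhamel's formula gives $\|\delta^k(e^{itb})\|\leq C\br t^k$, and hence
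\begin{equation}
\|e^{itb}\xi\|_s\leq C_s\br t^{|s|}\|\xi\|_s,\qquad
\|e^{itb}\xi\|_1\leq\|\xi\|_1+C|t|\,\|\xi\|.
\label{eq:peetre}
\end{equation}

An operator is \emph{smoothing} if it is bounded from $\H^{-s}$ to~$\H^s$ for all~$s$. Such operators form an ideal $\K$ in $\bigcup_m\OP^m$, and we write $T\equiv T'$ when $T-T'\in\K$. We fix a Dixmier trace $\Tr_\omega$, with generalized limit $\lim_\omega$, and put $\tau(T):=\Tr_\omega(T\La^{-p})$.

\begin{defn}
\label{df:axioms}
The triple satisfies the \emph{exact conditions} in dimension~$p$ \cite{ConnesGrav,ConnesRec} if the following hold.
\begin{enumerate}
\item[(1)] \emph{Dimension.} The eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ of $\La$ satisfy $\lambda_n^{-1}=O(n^{-1/p})$.
\item[(2)] \emph{Regularity.} For all $a\in\A$, both $a$ and $da$ lie in~$\OP^0$.
\item[(3)] \emph{Finiteness and absolute continuity.} As an $\A$-module, $\E\simeq e\A^n$ with $e=e^*=e^2$, and $\br{\xi,\eta}=\tau\bigl((\xi|\eta)\bigr)$ for the standard $\A$-valued hermitian form $(\xi|\eta)$.
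\item[(4)] \emph{First order.} $[da,b]=0$ for all $a,b\in\A$.
\item[(5)] \emph{Orientability.} There is a Hochschild $p$-cycle $c=\sum a_0\ox a_1\ox\cdots\ox a_p$ such that $\pi(c):=\sum a_0\,da_1\cdots da_p$ equals~$\gamma$. Here $\gamma=1$ for odd~$p$. For even~$p$, $\gamma$ is a selfadjoint unitary commuting with~$\A$ and anticommuting with~$D$.
\end{enumerate}
It satisfies the \emph{relaxed conditions} if (1)--(3) hold, and the equalities in (4) and~(5) are replaced by $[da,b]\equiv0$ and $\pi(c)\equiv\gamma$.
\end{defn}

\begin{rem}
The defects found in~\cite{DLSSV} change the spin $j$ by a bounded amount and have matrix elements $O(q^j)$, while the eigenvalues of $D$ are linear in~$j$. They are therefore smoothing operators. This is the sense in which we understand ``up to infinitesimals''.
\end{rem}

From now on the relaxed conditions are assumed. Let $X$ be the spectrum of the norm closure $A$ of~$\A$, let $\mu$ be the measure on~$X$ defined by~$\tau$, and let $E\to X$ be the hermitian bundle defined by~$e$. By~(3), $\H=L^2(X,\mu;E)$. Since $A$ acts faithfully, $\mu$ has full support and $E$ has positive rank everywhere. The columns $\xi_i$ of~$e$ form a frame: $\xi=\sum_i(\xi_i|\xi)\,\xi_i$. The function $\nu:=\sum_i(\xi_i|\xi_i)$ is the rank of~$E$. It takes finitely many positive values, so it is invertible in~$\A$. The next lemma is essentially in~\cite[\S2]{ConnesRec}.

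\begin{lem}
\label{lm:frechet}
We have $\A=A\cap\OP^0$. Thus $\A$ is a Fr\'echet algebra, stable under smooth functional calculus in any number of selfadjoint elements, and $d\colon\A\to\B(\H)$ is continuous. The hermitian form $\E\times\E\to\A$ is continuous, and for some $s_0$,
\begin{equation}
\sup_{x\in X}|\xi(x)|\leq C\|\xi\|_{s_0}.
\label{eq:sobolev}
\end{equation}
Every smoothing operator has a continuous integral kernel.
\end{lem}

\begin{proof}
If $f\in A$ preserves~$\E$, then $f=\nu^{-1}\sum_i(\xi_i|f\xi_i)\in\A$. So $\A=A\cap\OP^0$ is closed in~$\OP^0$. The functional calculus comes from Fourier inversion and the polynomial growth of $\delta^k(e^{itb})$. Continuity of~$d$ follows from the closed graph theorem.

The map $e\A^n\to\E$ is a continuous bijection of Fr\'echet spaces, hence a homeomorphism. This gives the continuity of the hermitian form, and also~\eqref{eq:sobolev}. The evaluation functionals $\xi\mapsto\br{v,\xi(x)}$, with $v\in E_x$, are therefore weakly continuous and locally bounded in~$\H^{-s_0}$ as functions of $(x,v)$. They are then norm continuous in~$\H^{-s_0-1}$. Pairing a smoothing operator with two such functionals gives its kernel.
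\end{proof}

In particular $\A$ contains partitions of unity. By a \emph{cutoff} we mean an element $\chi\in\A$ with $0\leq\chi\leq1$.

\begin{lem}
\label{lm:parts}
The functional $\tau$ is positive on $\B(\H)$ and vanishes on compact operators. If $Q\in\OP^1$, $h\in\A$ and $[Q,h]$ is bounded, then
$$
|\tau([Q,h])|\leq C\,\|h\|_{L^2(\mu)},
$$
where $C$ depends only on finitely many seminorms of~$Q$.
\end{lem}

\begin{proof}
Let $\Pi_N$ project onto the first $N$ eigenvectors of~$\La$. For bounded $T\geq0$, the sum of the $N$ largest eigenvalues of $T^{1/2}\La^{-p}T^{1/2}$ is at least $\Tr(T\La^{-p}\Pi_N)$. It exceeds this trace by at most $N\|T\|\lambda_{N+1}^{-p}=O(1)$. Put $R_N:=(1+N^{-2/p}\La^2)^{-1}$ and $F_N:=\La^{-p}R_N$. By~(1), the trace norm of $F_N-\La^{-p}\Pi_N$ is~$O(1)$. Hence
$$
\tau(T)=\lim\nolimits_\omega\frac{\Tr(TF_N)}{\log N}\qquad\text{for all }T\in\B(\H),
$$
which proves the first assertion.

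Let $Q':=\La^pQ\La^{-p}\in Q+\OP^0$. The operators
$$
M_N:=Q-F_N^{-1}QF_N=Q-Q'-N^{-2/p}[\La^2,Q']R_N
$$
are bounded uniformly in~$N$, since $[\La^2,Q']\in\OP^2$. Now $\Tr([Q,h]F_N)=\Tr(h[F_N,Q])=\Tr(hF_NM_N)$. In absolute value this is at most $C\Tr(h^*hF_N)^{1/2}(\Tr F_N)^{1/2}$. Divide by $\log N$ and apply $\lim_\omega$.
\end{proof}

\section{The Clifford relations}
\label{sec:clifford}

For $a,b\in\A$, put
$$
B_a:=-\tfrac12[D^2,a]\in\OP^1,\qquad g(a,b):=-\tfrac12(da\,db+db\,da)\in\OP^0 .
$$
If $a=a^*$, then $da$ is skewadjoint and $g(a,a)=(da)^*da\geq0$. Since $[D^2,a]=D\,da+da\,D$, we have
\begin{equation}
[B_a,b]\equiv g(a,b),
\label{eq:B-symbol}
\end{equation}
with equality under the exact conditions. The operator $g(a,b)$ need not lie in~$\A$, but it is central in the following sense.

\begin{lem}
\label{lm:central}
For $a,b,f\in\A$, the commutator $[g(a,b),df]$ is compact. Under the exact conditions it vanishes.
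\end{lem}

\begin{proof}
By polarization we may take $a=b=b^*$. Let $Q:=-\frac12[D^2,df]\in\OP^1$. The Jacobi identity gives $[Q,b]\equiv[B_b,df]$ and
$$
Z:=[[Q,b],b]\equiv[g(b,b),df].
$$
In particular $S:=[Z,b]$ is smoothing. Let $Q_t:=e^{-itb}Qe^{itb}$. By Taylor's formula, for $t\geq1$ and $\xi\in\E$,
$$
\|(Q_t+Q_{-t}-2Q+t^2Z)\xi\|\leq t^3\sup_{|r|\leq t}\|Se^{irb}\xi\|.
$$
Using~\eqref{eq:peetre} on both sides, we obtain
\begin{equation}
t^2\|Z\xi\|\leq C(\|\xi\|_1+t\|\xi\|)+Ct^8\|\xi\|_{-5}.
\label{eq:Z-bound}
\end{equation}
If $\xi$ lies in the spectral subspace $L\leq\La<2L$, the choice $t=L^{3/4}$ gives $\|Z\xi\|\leq CL^{-1/2}\|\xi\|$. Summing over $L=1,2,4,\dots$ shows that $Z$ is compact.

In the exact case all congruences are equalities and $S=0$. The last term of~\eqref{eq:Z-bound} is then absent, and letting $t\to\infty$ gives $Z=0$.
\end{proof}

\emph{Until the end of Section~\ref{sec:local-D} we assume $p\geq2$.}

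Choose selfadjoint $z_1,\dots,z_N\in\A$ whose complex span contains every entry of the cycle~$c$, and regard $z=(z_1,\dots,z_N)$ as a map $X\to\R^N$. Let $\mathcal C$ be the $C^*$-subalgebra of the Calkin algebra generated by $A$ and the~$dz_i$. Let $\mathcal G\subset\mathcal C$ be generated by $A$ and the $g(z_i,z_j)$. By Lemma~\ref{lm:central}, $\mathcal G$ is central in~$\mathcal C$. Each character $\varphi$ of~$\mathcal G$ defines a positive semidefinite matrix $g_\varphi:=\bigl(\varphi(g(z_i,z_j))\bigr)_{ij}$.

\begin{lem}
\label{lm:rank-two}
Every $g_\varphi$ has rank at least~$2$.
\end{lem}

\begin{proof}
The maps $a\mapsto da$ and $a\mapsto B_a$ are derivations. Apply
$$
a_0\ox\cdots\ox a_{p-1}\mapsto a_0\,da_1\cdots da_{p-2}\,B_{a_{p-1}}
$$
to the Hochschild boundary of~$c$, which is zero. By the Leibniz rule the sum telescopes, leaving $\sum[a_0\,da_1\cdots da_{p-2}B_{a_{p-1}},a_p]=0$. By~\eqref{eq:B-symbol} this gives $\sum a_0\,da_1\cdots da_{p-2}\,g(a_{p-1},a_p)\equiv0$. Therefore
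$$
\gamma\equiv\pi(c)\equiv\tfrac12\sum a_0\,da_1\cdots da_{p-2}\,[da_{p-1},da_p].
$$

Take an irreducible representation of~$\mathcal C$ with central character~$\varphi$ on~$\mathcal G$. It annihilates $d(v\cdot z)$ whenever $v\in\ker g_\varphi$. If $g_\varphi$ had rank at most one, the images of the $dz_i$ would be proportional to one another, and so would commute. The representation would then annihilate~$\gamma$, which is unitary.
\end{proof}

\begin{prop}
\label{pr:morawetz}
There is an $\eta>0$ such that
$$
\sup_{w\in\R^N}\int_X|z-w|^{-1-\eta}\,d\mu<\infty .
$$
In particular every level set of~$z$ is $\mu$-null, and $\mu$ has no atoms.
\end{prop}

\begin{proof}
The spectrum of $\mathcal G$ is compact. So there are $c_0,C_0>0$ such that the second largest eigenvalue of each $g_\varphi$ is at least~$c_0$, and the largest is at most~$C_0$. Put $\eta:=\min(\frac12,c_0/2C_0)$. For $\eps>0$ define elements of~$\A$ by
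$$
\varrho:=(\eps^2+|z-w|^2)^{1/2},\qquad \theta_j:=(z_j-w_j)/\varrho,\qquad h_j:=\theta_j\varrho^{-\eta}.
$$

The chain rule $d(h(z))=\sum_i(\del_ih)(z)\,dz_i$ holds modulo compact operators. Indeed, it holds for polynomials~$h$, and hence for all smooth~$h$ by continuity of~$d$. Thus, in the Calkin algebra,
$$
\sum_j[B_{z_j},h_j]
=\varrho^{-1-\eta}\sum_{i,j}\bigl(\delta_{ij}-(1+\eta)\theta_i\theta_j\bigr)\,g(z_i,z_j).
$$
This is an element of~$\mathcal G$. Since $|\theta|\leq1$, testing it on characters shows that it is at least $(c_0-\eta C_0)\varrho^{-1-\eta}\geq\frac12c_0\,\varrho^{-1-\eta}$.

Let $I:=\int\varrho^{-1-\eta}\,d\mu$. Lemma~\ref{lm:parts} now gives
$$
\tfrac12c_0I\leq C\Bigl(\int\varrho^{-2\eta}\,d\mu\Bigr)^{1/2}\leq C\,(\mu(X)+I)^{1/2},
$$
with $C$ independent of $w$ and~$\eps$. So $I$ is uniformly bounded, and we may let $\eps\to0$.
\end{proof}

\section{Almost local operators}
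\label{sec:almost-local}

\begin{defn}
A continuous linear map $T\colon\E\to\E$ is \emph{almost local} if $[T,a]\in\K$ for all $a\in\A$. We denote the space of such maps by~$\P$.
\end{defn}

The intersection $\P\cap\OP^0$ is a $*$-algebra containing every~$da$. Our aim is to prove that $\P=\End_\A\E\oplus\K$.

\subsection{The continuous symbol}

Since $\mu$ has no atoms, a nonzero bundle endomorphism of~$E$ is never a compact operator on~$\H$. So $C(X;\End E)$ embeds in the Calkin algebra.

\begin{prop}
\label{pr:cont-symbol}
Each $T\in\P$ is uniquely of the form $T=m_T+K_T$, with $m_T\in C(X;\End E)$ and $K_T$ compact. On $\P\cap\OP^0$ the map $T\mapsto m_T$ is a $*$-homomorphism.
\end{prop}

\begin{proof}
Let $S_a(x,y)$ be the kernel of $S_a:=[a,T]$. The identity $[a,S_b]=[b,S_a]$ says that
$$
(a(x)-a(y))\,S_b(x,y)=(b(x)-b(y))\,S_a(x,y).
$$
For $z(x)\neq z(y)$, put
$$
K(x,y):=\sum_j\frac{z_j(x)-z_j(y)}{|z(x)-z(y)|^2}\,S_{z_j}(x,y).
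$$
Then $(a(x)-a(y))K(x,y)=S_a(x,y)$ and $|K(x,y)|\leq C|z(x)-z(y)|^{-1}$.

By Proposition~\ref{pr:morawetz}, the integral of $|K|$ in either variable over the set $|z(x)-z(y)|\leq\eps$ is $O(\eps^\eta)$, uniformly in the other variable. By Schur's test, $K$ defines an operator $K_T$ which is a norm limit, both on $L^2$ and on~$L^\infty$, of operators with continuous kernels. So $K_T$ is compact and maps $\E$ into $C(X;E)$. Moreover $[a,K_T]=[a,T]$. Hence $T-K_T\colon\E\to C(X;E)$ is $\A$-linear, and is therefore a continuous bundle map. The remaining assertions follow from the embedding in the Calkin algebra.
\end{proof}

Fix $x\in X$. The matrices $m_{g(z_i,z_j)}(x)$ commute. Their joint eigenspaces in~$E_x$ give finitely many characters $\varphi$ of~$\mathcal G$. By Lemma~\ref{lm:rank-two}, a generic plane in~$\R^N$ meets each of the corresponding spaces $\ker g_\varphi$ only in~$0$. We thus obtain selfadjoint $b_1,b_2\in\A$ and an open neighbourhood $U$ of~$x$ such that
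\begin{equation}
m_{g(b,b)}>0\ \text{ on }U\qquad\text{for all } b\in\Sf:=\{\,b_1\cos\vartheta+b_2\sin\vartheta:\vartheta\in\R\,\}.
\label{eq:circle}
\end{equation}

\subsection{Decay of oscillating sections}

\begin{lem}
\label{lm:decay}
For each compact $L\subset U$ and each $\alpha>0$, there are $s$ and~$C$ such that
\begin{equation}
\|e^{itb}\xi\|_{-s}\leq C\br t^{-\alpha}\|\xi\|_s
\label{eq:decay}
\end{equation}
for all $t\in\R$, all $b\in\Sf$, and all $\xi\in\E$ supported in~$L$.
\end{lem}

\begin{proof}
Choose cutoffs $\chi,\chi'$ supported in~$U$, with $\chi=1$ on~$L$ and $\chi'=1$ on $\supp\chi$. The operator $g(b,b)+1-\chi'$ is a strictly positive bundle map plus a compact operator, and both summands depend continuously on $b\in\Sf$. Hence there are a constant $C_1$ and a finite-rank spectral projection $\Pi$ of~$\La$ such that
$$
H_b:=g(b,b)+1-\chi'+C_1\Pi
$$
is bounded below by a positive constant, uniformly in~$b$. Its inverse lies in $\P\cap\OP^0$.

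Put $P:=\chi H_b^{-1}B_b\,\chi\in\OP^1$. By~\eqref{eq:B-symbol}, $[P,f]\equiv\chi H_b^{-1}g(b,f)\chi$ for $f\in\A$. In particular,
$$
[P,b]=\chi^2+S,\qquad\text{with } S=\chi'S\chi'\in\K .
$$
The operators $P$ and~$S$ stay in bounded subsets of $\OP^1$ and~$\K$ as $b$ varies. Duhamel's formula gives
\begin{equation}
[P,e^{itb}]=it\,e^{itb}\chi^2+i\int_0^te^{i(t-r)b}\,S\,e^{irb}\,dr .
\label{eq:duhamel}
\end{equation}

Let $f\in\A$ be supported in~$L$. Then $[P,fe^{itb}]\equiv[P,f]e^{itb}+it\,fe^{itb}$, so Lemma~\ref{lm:parts} yields
$$
|t|\,\Bigl|\int fe^{itb}\,d\mu\Bigr|\leq C(\|f\|+\|df\|).
$$
Take $f=(\zeta|\xi)$ with $\zeta\in\E$ arbitrary. By Lemma~\ref{lm:frechet}, we get~\eqref{eq:decay} for $\alpha=1$.

Now suppose that \eqref{eq:decay} holds with exponent~$\alpha$ for all compact subsets of~$U$, and choose $s$ that works for $\supp\chi'$. Apply~\eqref{eq:duhamel} to a section $\xi$ supported in~$L$. The sections $P\xi$ and $Se^{irb}\xi$ are supported in $\supp\chi'$, and
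$$
\|Se^{irb}\xi\|_s\leq C\|e^{irb}\xi\|_{-s}\leq C\br r^{-\alpha}\|\xi\|_s .
$$
Therefore
$$
|t|\,\|e^{itb}\xi\|_{-s-1}\leq C\Bigl(\br t^{-\alpha}+\int_0^{|t|}\br{|t|-r}^{-\alpha}\br r^{-\alpha}\,dr\Bigr)\|\xi\|_{s+1}.
$$
If $\alpha=1$, the bracket is $O(\br t^{-1/2})$, and we get the exponent~$\frac32$. If $\alpha>1$, it is $O(\br t^{-\alpha})$, and we get the exponent $\alpha+1$. Induction finishes the proof.
\end{proof}

Combining this with~\eqref{eq:peetre}, we see that for each $S\in\K$ and all $s,\alpha$ there is an $s'$ such that
\begin{equation}
\|e^{-itb}Se^{itb}\xi\|_s\leq C\br t^{-\alpha}\|\xi\|_{s'}\qquad(\supp\xi\subset L).
\label{eq:S-decay}
\end{equation}
By the Leibniz rule, the $(m+1)$-fold commutator of $D^m$ with~$b$ is smoothing. Taylor's formula and~\eqref{eq:S-decay} then give, for each~$s$ and a suitable~$s'$,
\begin{equation}
\|e^{-itb}D^me^{itb}\xi\|_s\leq C\br t^m\|\xi\|_{s'}\qquad(\supp\xi\subset L).
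\label{eq:wkb}
\end{equation}

\begin{prop}
\label{pr:smooth-symbol}
If $T\in\P$, then $m_T\in\End_\A\E$ and $K_T$ is smoothing.
\end{prop}

\begin{proof}
Let $\chi$ be a cutoff with support $L\subset U$, and let $\xi\in\E$ and $b\in\Sf$. We have
$$
e^{-itb}Te^{itb}\chi\xi=T\chi\xi+i\int_0^te^{-irb}[T,b]\,e^{irb}\chi\xi\,dr .
$$
By~\eqref{eq:S-decay}, the right hand side converges in~$\E$ as $t\to\infty$. Since $e^{itb}\chi\xi\to0$ weakly and $K_T$ is compact, the left hand side converges in~$\H$ to $m_T\chi\xi$. So $m_T\chi\xi\in\E$, and a partition of unity shows that $m_T$ preserves~$\E$. We also obtain, for \emph{every} $b\in\Sf$,
$$
\zeta:=\chi K_T\chi\,\xi=\int_0^\infty e^{-irb}\zeta_b(r)\,dr,
\qquad\text{where } \zeta_b(r):=-i\chi[T,b]\,e^{irb}\chi\xi .
$$
The integral converges in~$\E$. The sections $\zeta_b(r)$ are supported in~$L$. By~\eqref{eq:peetre} they satisfy $\|\zeta_b(r)\|_s\leq C_{s,l}\br r^l\|\xi\|_{-l}$ for all $s,l\geq0$.

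To estimate $\|D^k\zeta\|^2=\br{\zeta,D^{2k}\zeta}$, we use $b=b_1$ for the first copy of~$\zeta$ and $b=b_2$ for the second:
$$
\|D^k\zeta\|^2=\int_0^\infty\!\!\int_0^\infty
\bigl\langle e^{i(r'b_2-rb_1)}\zeta_{b_1}(r),\ e^{ir'b_2}D^{2k}e^{-ir'b_2}\zeta_{b_2}(r')\bigr\rangle\,dr\,dr'.
$$
Here $r'b_2-rb_1=tb$ with $b\in\Sf$ and $t=(r^2+r'^2)^{1/2}$. Apply~\eqref{eq:decay} to the first vector and~\eqref{eq:wkb} to the second. For every~$\alpha$, the integrand is at most $C\br t^{-\alpha+2k+2l}\|\xi\|_{-l}^2$. Hence $\|D^k\zeta\|\leq C\|\xi\|_{-l}$ for all $k$ and~$l$, which means that $\chi K_T\chi\in\K$.

Finally, $K_T\chi^2=\chi K_T\chi+[T,\chi]\chi$ is smoothing. It remains to sum over a partition of unity of the form $\sum\chi^2=1$.
\end{proof}

\section{The local part of the Dirac operator}
\label{sec:local-D}

Put $\sigma(a):=m_{da}$. By Propositions \ref{pr:cont-symbol} and~\ref{pr:smooth-symbol}, $\sigma\colon\A\to\End_\A\E$ is a derivation with
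$$
\sigma(a)\equiv da,\qquad \sigma(a)^*=-\sigma(a^*),\qquad \|\sigma(a)\|\leq\|da\|.
$$
The operator $D_1\xi:=\sum_i\sigma\bigl((\xi_i|\xi)\bigr)\xi_i$ is continuous on~$\E$, by the closed graph theorem, and it satisfies $[D_1,a]=\sigma(a)$. So $D-D_1$ is itself almost local, and we may apply Proposition~\ref{pr:smooth-symbol} a second time. This leads to our first theorem.

\begin{thm}
\label{th:exact}
Let $(\A,\H,D)$ satisfy the relaxed conditions in dimension $p\geq2$. There is a unique smoothing operator $S$ such that $D_0:=D-S$ satisfies $[[D_0,a],b]=0$ for all $a,b\in\A$. It is selfadjoint, and $(\A,\H,D_0)$ satisfies the exact conditions with the same $c$ and~$\gamma$.
\end{thm}

\begin{proof}
Take $S:=K_{D-D_1}$. Then $D_0=D_1+m_{D-D_1}$, and so $[D_0,a]=\sigma(a)$.

A smoothing operator commuting with~$\A$ is a compact bundle map, hence zero. Applying this twice shows that $S'=0$ whenever $S'\in\K$ and $[[S',a],b]=0$ for all~$a,b$. This is the uniqueness of~$S$. Uniqueness gives $S^*=S$, and also $\gamma S\gamma=-S$ for even~$p$. The operator $\sum a_0\,\sigma(a_1)\cdots\sigma(a_p)-\gamma$ is smoothing and commutes with~$\A$, so it vanishes.

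Finally, $D_0^k-D^k\in\K$ for all~$k$, so $D_0$ defines the same Sobolev spaces as~$D$. The resolvent formula for fractional powers shows that $(1+D_0^2)^{r/2}\equiv\La^r$ for every real~$r$. Thus conditions (1)--(3) are unaffected.
\end{proof}

\section{Vector fields and their flows}
\label{sec:fields}

\emph{In this section we assume the exact conditions, with any $p\geq1$.} Each $da$ is now a bundle endomorphism, and $D$ does not enlarge supports.

\begin{defn}
A \emph{vector field} is a continuous derivation $V\colon\A\to\A$, commuting with the involution, for which there is an element $\dv V\in\A$ such that
$$
\int Va\,d\mu=-\int a\,\dv V\,d\mu\qquad\text{for all } a\in\A .
$$
\end{defn}

Vector fields are closed under commutators and under multiplication by selfadjoint elements of~$\A$. Like all derivations, they do not enlarge supports. For $\xi,\eta\in\E$, the map $a\mapsto(\xi|da\,\eta)$ is a continuous derivation, and its integral is $\br{D\xi,a\eta}-\br{\xi,aD\eta}$. So its real and imaginary parts are vector fields.

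\begin{lem}
\label{lm:count}
Let $V_1,\dots,V_m$ be vector fields and let $b_1,\dots,b_m\in\A$ be selfadjoint. If $\det(V_ib_j)$ is nonzero at some point, then $m\leq p$.
\end{lem}

\begin{proof}
After replacing the $V_i$ by $\A$-linear combinations, we may assume that $V_ib_j=\delta_{ij}$ on a nonempty open set. Take a unit vector $\xi\in\E$ supported there, and put $\psi_k:=e^{ik\cdot b}\xi$ for $k\in\Z^m$. Repeated integration by parts shows that $\br{\psi_k,\psi_{k'}}$ decays faster than any power of $|k-k'|$. The Gram matrix of the $\psi_k$ is therefore bounded, so that
$$
\sum_k|\br{\eta,\psi_k}|^2\leq C\|\eta\|^2\qquad\text{for all }\eta\in\H .
$$

On the other hand, $\|\psi_k\|_1\leq C'R$ whenever $|k|\leq R$ and $R\geq1$. If $\Pi$ projects onto the spectral subspace $\La\leq2C'R$, then $\|\Pi\psi_k\|^2\geq\frac34$ for all these~$k$. Thus the number of such $k$ is at most $\frac43C\Tr\Pi$, which is $O(R^p)$ by condition~(1).
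\end{proof}

\begin{lem}
\label{lm:antisym}
The operator $\pi(c)$ is unchanged if $c$ is antisymmetrized in its last $p$ entries.
\end{lem}

\begin{proof}
For derivations $\delta_1,\dots,\delta_p$ of~$\A$, consider the element $\sum a_0\,\delta_1(a_1)\cdots\delta_p(a_p)$. It is the pairing of~$c$ with the cup product $\delta_1\cup\cdots\cup\delta_p$. The cochain $\delta_i\cup\delta_{i+1}+\delta_{i+1}\cup\delta_i$ is the Hochschild coboundary of $-\delta_i\circ\delta_{i+1}$; this is a case of the graded commutativity of~\cite{Gerstenhaber}. Since $c$ is a cycle, the pairing is alternating in the~$\delta_i$. It therefore depends only on the antisymmetrization of~$c$. Each matrix entry $(\xi_k|\pi(c)\xi_l)$ is a sum of such pairings, formed from the derivations $a\mapsto(\xi_i|da\,\xi_j)$.
\end{proof}

\begin{prop}
\label{pr:frames}
Each $x\in X$ has an open neighbourhood $U$ for which there are selfadjoint $z_1,\dots,z_p\in\A$ and vector fields $\del_1,\dots,\del_p$ satisfying, on~$U$,
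$$
\del_iz_j=\delta_{ij},\qquad [\del_i,\del_j]=0,\qquad da=\sum_i(\del_ia)\,dz_i\quad(a\in\A).
$$
Moreover, the matrix $\bigl(g(z_i,z_j)\bigr)$ is positive definite on $E\ox\C^p$ over~$U$.
\end{prop}

\begin{proof}
Let $W\subset\End E_x$ be the real vector space of all $da(x)$ with $a=a^*$. Lemma~\ref{lm:count}, applied to the real and imaginary parts of the matrix entries of~$d$, gives $\dim W\leq p$.

By Lemma~\ref{lm:central}, $E_x$ is the sum of the joint eigenspaces of the matrices $g(a,b)(x)$, and each of them is invariant under~$W$. On such an eigenspace $E'$, $g$~is a scalar positive semidefinite form on~$W$, whose null vectors act as zero on~$E'$. If its rank were less than~$p$, every antisymmetrized product of $p$ elements of~$W$ would vanish on~$E'$. By Lemma~\ref{lm:antisym}, so would~$\gamma$. Hence $\dim W=p$, and each of these forms is positive definite.

Choose $z_1,\dots,z_p$ so that the $dz_i(x)$ form a basis of~$W$. Then $\bigl(g(z_i,z_j)\bigr)$ is positive definite near~$x$. Suitable $\A$-linear combinations $\del_i$ of the vector fields just used satisfy $\del_iz_j=\delta_{ij}$ near~$x$. Let $U$ be an open neighbourhood where both properties hold.

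By Lemma~\ref{lm:count}, a vector field that annihilates every $z_j$ on~$U$ must vanish on~$U$. Therefore $V=\sum_i(Vz_i)\,\del_i$ on~$U$ for every vector field~$V$. Applying this to $[\del_i,\del_j]$ and to the matrix entries of~$d$ gives the remaining identities.
\end{proof}

The next proposition takes the place of strong regularity. Although the operators $B_{z_j}$ have matrix-valued symbols, we can now combine them into regular operators with scalar symbols.

\begin{prop}
\label{pr:flows}
Let $\chi$ be a cutoff supported in~$U$, and let $V:=\chi\del_i$. There is a one-parameter group $\alpha_t$ of continuous $*$-automorphisms of~$\A$ such that each map $t\mapsto\alpha_t(a)$ is smooth and
$$
\frac{d}{dt}\alpha_t(a)=V\alpha_t(a)=\alpha_t(Va).
$$
\end{prop}

\begin{proof}
Let $\chi'$ be a cutoff supported in~$U$ and equal to~$1$ on $\supp\chi$. The matrix $\bigl(g(z_j,z_k)+(1-\chi')\delta_{jk}\bigr)$ is strictly positive on all of~$X$. Its inverse $(G_{jk})$ has entries in~$\OP^0$ that commute with~$\A$. Put
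$$
P':=\chi\sum_jG_{ij}B_{z_j},\qquad P:=\tfrac12(P'-P'^*)\in\OP^1 .
$$
By~\eqref{eq:B-symbol} and Proposition~\ref{pr:frames},
$$
[P',a]=\chi\sum_{j,k}G_{ij}\,g(z_j,z_k)\,\del_ka=Va .
$$
Hence also $[P,a]=Va$.

Since $P$ and $[\La,P]$ lie in $\OP^1$, Nelson's commutator theorem \cite[Thm.~X.37]{ReedS} shows that $P$ is essentially skewadjoint on~$\E$. Each $\La^sP\La^{-s}$ is a bounded perturbation of~$P$. Consequently the unitary group $U_t:=e^{tP}$ restricts to a strongly continuous group on every~$\H^s$, and to a smooth one on~$\E$.

For $\xi,\eta\in\E$, put $f_t:=(U_t\xi|U_t\eta)$. For every $a\in\A$,
$$
\int a\,\dot f_t\,d\mu=-\br{U_t\xi,[P,a]\,U_t\eta}=-\int(Va)f_t\,d\mu=\int a\,(V+\dv V)f_t\,d\mu .
$$
Thus $\dot f_t=(V+\dv V)f_t$. It follows that
$$
f_t^a:=\sum_j\bigl(U_t\xi_j\,\big|\,U_t\,a\nu^{-1}\xi_j\bigr)
$$
is a smooth $\A$-valued solution of this equation with initial value~$a$. For small~$|t|$ the element $f_t^1$ is invertible, and $a_t:=f_t^a/f_t^1$ solves $\dot a_t=Va_t$ with $a_0=a$. Then $U_{-t}a_tU_t$ has zero derivative on~$\E$, so that $U_taU_{-t}=a_t\in\A$. Since the range of $t$ does not depend on~$a$, the formula $\alpha_t(a):=U_taU_{-t}$ defines the required group for all~$t$.
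\end{proof}

By Gelfand duality, $\alpha_t(a)=a\circ\phi_t$ for a continuous flow $\phi$ on~$X$.

\section{The manifold}
\label{sec:manifold}

We keep the exact conditions and the notation of Proposition~\ref{pr:frames}, normalized so that $z(x)=0$.

\begin{prop}
\label{pr:charts}
The map $z=(z_1,\dots,z_p)$ is a homeomorphism from a neighbourhood of~$x$ onto a neighbourhood of $0$ in~$\R^p$, and $a\circ z^{-1}$ is smooth for every $a\in\A$.
\end{prop}

\begin{proof}
Choose $\chi$ equal to~$1$ on an open neighbourhood $U_0$ of~$x$. Let $\alpha^i$ and $\phi^i$ be the groups and flows generated by $V_i:=\chi\del_i$, and put
$$
\Phi_t:=\phi^1_{t_1}\circ\cdots\circ\phi^p_{t_p}\qquad(t\in\R^p).
$$
For $y$ near~$x$ and small~$t$, all the trajectories involved stay in~$U_0$. So $z(\Phi_ty)=z(y)+t$ and $z(\Phi_t^{-1}y)=z(y)-t$.

For $a\in\A$, the map $F(t):=a\circ\Phi_t$ is smooth from $\R^p$ to~$\A$. We have
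$$
V_i\alpha^j_r-\alpha^j_rV_i=\int_0^r\alpha^j_{r-r'}\,[V_i,V_j]\,\alpha^j_{r'}\,dr',
$$
and $[V_i,V_j]$ vanishes on~$U_0$. Hence, near~$x$ and for small~$t$,
\begin{equation}
\frac{\del F}{\del t_i}=V_iF(t).
\label{eq:transport}
\end{equation}

Fix $\theta\in C_c^\infty(\R^p)$ with $0\leq\theta\leq1$ and $\theta=1$ near~$0$, and define
$$
\tilde a(y):=\theta(-z(y))\,a\bigl(\Phi_{-z(y)}\,y\bigr).
$$
Write $\theta(t)F(t)=\int e^{ik\cdot t}\hat F(k)\,dk$, where $\hat F$ is rapidly decreasing with values in~$\A$. Then $\tilde a=\int e^{-ik\cdot z}\hat F(k)\,dk$ belongs to~$\A$. By~\eqref{eq:transport}, all $V_i\tilde a$ vanish on a neighbourhood $U_1\subset U_0$ of~$x$ which does not depend on~$a$. So $d\tilde a=0$ on~$U_1$. Also, $\tilde a=a$ on the fibre $\Sigma:=z^{-1}(0)$.

We claim that $x$ is isolated in~$\Sigma$. Take $\xi\in\E$ supported in~$U_1$ with $|\xi(x)|=2$. Let $y_1,\dots,y_l$ be distinct points of~$\Sigma$ at which $|\xi|\geq1$, and choose cutoffs $a_j$ with disjoint supports and $a_j(y_j)=1$. Then $\sum_j\tilde a_j^2\leq1$, and $D^k(\tilde a_j\xi)=\tilde a_jD^k\xi$ for all~$k$. By~\eqref{eq:sobolev},
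$$
l\leq\sum_j|(\tilde a_j\xi)(y_j)|^2\leq C\sum_j\sum_{k\leq s_0}\|\tilde a_jD^k\xi\|^2\leq C\sum_{k\leq s_0}\|D^k\xi\|^2 .
$$
So $l$ is bounded, which proves the claim.

For $y$ close to~$x$, the point $\Phi_{-z(y)}y$ lies in~$\Sigma$ and is close to~$x$, so it equals~$x$. Therefore $t\mapsto\Phi_{-t}^{-1}(x)$ is a continuous two-sided local inverse of~$z$. Its composition with any $a\in\A$ is smooth, by Proposition~\ref{pr:flows}.
\end{proof}

We can now collect the results of the preceding sections.

\begin{thm}
\label{th:main}
Let $(\A,\H,D)$ be a commutative spectral triple. Suppose that it satisfies either the exact conditions in dimension $p\geq1$, or the relaxed conditions in dimension $p\geq2$. Then there are a closed oriented smooth $p$-dimensional manifold~$X$, a smooth positive density~$\mu$ on~$X$, and a smooth hermitian vector bundle $E\to X$, such that
$$
\A=C^\infty(X),\qquad \H=L^2(X,\mu;E),\qquad D=D_0+S .
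$$
Here $D_0$ is a selfadjoint elliptic differential operator of first order, and $S$ is a selfadjoint smoothing operator. This decomposition of $D$ is unique, and $S=0$ under the exact conditions.
\end{thm}

\begin{proof}
By Theorem~\ref{th:exact} we may assume the exact conditions. The charts of Proposition~\ref{pr:charts} are smoothly compatible, because their components lie in~$\A$. They make $X$ a closed manifold with $\A\subset C^\infty(X)$. The reverse inclusion follows from smooth functional calculus and a partition of unity. Hence $E$ is a smooth bundle and $\E=C^\infty(X;E)$.

In a chart, $\del_i=\del/\del z_i$. The measure $\mu$ satisfies $\del_i\mu=(\dv\del_i)\,\mu$ in the sense of distributions, so it is locally a smooth density which is either zero or nowhere zero. Since it has full support, it is positive.

In a local trivialization of~$E$, the operator $D-\sum_idz_i\,\del_i$ commutes with~$\A$, by Proposition~\ref{pr:frames}. So $D$ is a first-order differential operator. For $v\in\R^p\setminus\{0\}$, the square of $\sum_iv_i\,dz_i$ is $-\sum_{i,j}v_iv_j\,g(z_i,z_j)$, which is invertible. Thus $D$ is elliptic. A differential operator that is smoothing is zero, so the decomposition is unique.

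Finally, let $d_X$ be the de Rham differential, and consider the complex $p$-form
$$
\Omega:=\sum a_0\,d_Xa_1\wedge\cdots\wedge d_Xa_p .
$$
In a chart, write $\Omega=f\,d_Xz_1\wedge\cdots\wedge d_Xz_p$. By Lemma~\ref{lm:antisym}, $\gamma=fY$, where $Y$ is the antisymmetrized product of $dz_1,\dots,dz_p$. Now $Y^*=(-1)^{p(p+1)/2}Y$, and $\gamma$ is a selfadjoint unitary. Hence either $\Omega$ or~$i\Omega$, according to the value of~$p$, is a real form that vanishes nowhere. It orients~$X$.
\end{proof}

Conversely, every closed oriented manifold carries a triple satisfying the exact conditions \cite[Thm.~1.1]{ConnesRec}.

\section{The real structure}
\label{sec:real}

For a commutative geometry, the reality axiom of \cite{ConnesReal,ConnesGrav} asks for an antiunitary $J$ with $Ja^*J^{-1}=a$. It also requires $J^2=\pm1$, $JD=\pm DJ$ and, for even~$p$, $J\gamma=\pm\gamma J$, with signs prescribed by $p$ modulo~$8$. In the spirit of~\cite{DLSSV}, we call $J$ a \emph{relaxed real structure} if it satisfies these sign rules but only $Ja^*J^{-1}\equiv a$.

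\begin{thm}
\label{th:spin}
Let $(\A,\H,D)$ satisfy the relaxed conditions in dimension $p\geq2$, and suppose that $\E$ has rank $2^{\lfloor p/2\rfloor}$. Then $X$ is a Riemannian spin$^c$ manifold with spinor bundle~$E$, and $D$ is the sum of a Dirac operator, a selfadjoint bundle endomorphism and a smoothing operator. If there is a relaxed real structure~$J$, then $X$ is a spin manifold, and $J$ differs from a charge conjugation by a smoothing operator.
\end{thm}

\begin{proof}
Apply the proof of Proposition~\ref{pr:frames} to~$D_0$. Each eigenspace $E'$ is a module over a nondegenerate Clifford algebra on $p$ generators, so its dimension is at least $2^{\lfloor p/2\rfloor}$. Hence $E'=E_x$. Thus $g$ is a scalar Riemannian metric and $E$ is a spinor bundle. By Connes' trace theorem \cite[Thm.~7.18]{Polaris}, $\mu$ is a constant multiple of the Riemannian density. The operator $D_0$ has the principal symbol of a spin$^c$ Dirac operator, so it differs from one by a selfadjoint bundle endomorphism.

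Since $J$ commutes with~$\La$, it preserves every~$\H^s$. Let $\chi$ be a cutoff supported in an open set over which $E$ is trivial, and let $\kappa$ be complex conjugation in a smooth orthonormal frame there. The linear operator $J\kappa\chi$ is almost local. By Proposition~\ref{pr:smooth-symbol}, $J\chi^2=(J\kappa\chi)(\kappa\chi)$ is an antilinear bundle map plus a smoothing operator. Summing over a partition of unity, we get $J\equiv J_0$ for a smooth antilinear bundle map~$J_0$.

The relations $J_0^*J_0=1$, $J_0^2=\pm1$, $J_0\sigma(a)=\pm\sigma(a^*)J_0$ and $J_0\gamma=\pm\gamma J_0$ hold modulo smoothing operators. They are relations between bundle maps, so they hold exactly. Thus $J_0$ is a charge conjugation, and a spinor bundle with a charge conjugation defines a spin structure \cite{Plymen}, \cite[\S9.2]{Polaris}.
\end{proof}

We end with some comments on the hypotheses.

\begin{rem}
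Take two distinct metrics with the same volume form on a closed spin manifold. The direct sum of their Dirac operators satisfies the exact conditions. The endomorphism exchanging the two summands is not regular, so strong regularity fails; the failure for direct sums was noted in~\cite{ConnesRec}. Such triples are covered by Theorem~\ref{th:main}.
\end{rem}

\begin{rem}
Theorem~\ref{th:exact} is false for $p=1$. On the circle, let $F$ be the sign of $-i\,d/d\vartheta$, taken to be $1$ on constants. Then $[F,a]$ is smoothing for every smooth~$a$, and $D:=-i\,d/d\vartheta+F$ satisfies the relaxed conditions. But $D$ is not a smoothing perturbation of a differential operator. We do not decide whether $X$ must be a manifold under the relaxed conditions with $p=1$. Nor do we treat defects that have rapidly decreasing singular values without being smoothing.
\end{rem}

\begin{rem}
Orientability cannot be omitted from the relaxed conditions. Let $X=\{0,1\}^{\mathbb N}$ with its Haar measure. Let $Q_n$ project $L^2(X)$ onto the functions of the first $n$ coordinates that are orthogonal to the functions of the first $n-1$. Following~\cite{ChristensenI}, put $D:=\sum_{n\geq1}2^{n/p}Q_n$. Its smooth vectors form an algebra~$\A$ of continuous functions, since $\|Q_nf\|_\infty\leq2^{n/2}\|Q_nf\|_2$. A function of the first $n$ coordinates commutes with $Q_m$ for $m>n$, and it follows that $[D,a]$ is smoothing for every $a\in\A$. The functional $\tau$ is translation invariant, so after a rescaling of~$D$ it gives the Haar measure. Conditions (1)--(3) and the relaxed first-order condition then hold, although $X$ is a Cantor set.
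\end{rem}

\end{document}
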